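# Uniformization of groups definable in $p$-adically closed fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Acosta classified the one-dimensional groups definable in a $p$-adically closed field, up to finite index and a finite kernel. We extend his description to every dimension, with no commutativity or amenability hypothesis. Up to finite index and a finite central kernel, every definable group is the quotient by a central lattice of an open subgroup of a cover of an algebraic group. For definably amenable groups no finite kernel is needed, which in dimension one answers a question of Acosta. Over $\mathbb Q_p$ we obtain the conjecture that $p$-adic Nash groups are algebraic up to finite index and finite kernel.

## 1. Introduction

Let $K$ be a model of $\mathrm{Th}(\mathbb Q_p)$, with valuation $v$, valuation ring $\mathcal O$ and value group $\Gamma$. "Definable" allows parameters. The group $G$ under study lives in some $K^n$, while auxiliary sets and quotients may involve imaginaries.

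### Previous results

- Acosta [A1] listed the one-dimensional definable groups, up to a finite-index subgroup and a quotient by a finite subgroup. Two of his eight families are quotients by lattices. For these he left open whether the finite subgroup is needed.
- Hrushovski and Pillay [HP] showed that a definable group is locally isomorphic to an algebraic group. For definably amenable $G$, Montenegro, Onshuus and Simon [MOS] obtained a map with finite kernel from a type-definable subgroup of bounded index to an algebraic group.
- Over $\mathbb Q_p$ itself, Johnson and Yao proved that abelian groups [JY1], and then definably amenable groups [JY2], are open subgroups of algebraic groups up to finite index and finite kernel. The statement for all groups is Conjecture 1.3 in the 2026 paper of Pillay, Yao and Zhang [PYZ].
- Over arbitrary $K$, [PYZ] shows that a definably amenable group has a normal subgroup with definable $f$-generics and definably compact quotient. This does not describe the definably compact groups, among which Acosta's lattice quotients occur.

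### New results

Suppose $K$ is $\aleph_1$-saturated. A map on a countable union of definable sets is *locally definable* if its restriction to each definable subset is definable.

For $a\in\Gamma$ with $a>\mathbb Z$, put $\Gamma(a)=\bigcup_n[-na,na]$. A **box group** is a group
$$B=\Gamma^s\times\Gamma(a_1)\times\dots\times\Gamma(a_r).$$
Taking standard parts of $x_i/a_i$ in the last $r$ coordinates gives a homomorphism $\mathrm{st}:B\to\mathbb R^r$. A **lattice** in $B$ is a subgroup that $\mathrm{st}$ maps isomorphically onto a lattice in $\mathbb R^r$. The quotient of $B$ by a lattice is a group definable in $\Gamma$.

Let $H$ be a connected algebraic group over $K$, and let $t:H(K)\to B_H/\Lambda_H$ be a definable homomorphism to such a quotient. The associated **tropical cover** of $H(K)$ is
$$\widetilde H=\{(h,\gamma)\in H(K)\times B_H: t(h)=\gamma+\Lambda_H\},\qquad \operatorname{trop}(h,\gamma)=\gamma .$$

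A group is **uniformized by $H$** if it has the form $U/\Lambda$, where $\Lambda\le U\le\widetilde H$ for some tropical cover and:

1. $\operatorname{trop}(U)=\beta(B)$, for a box group $B$ and an injective homomorphism $\beta:B\to B_H$ given by an integer matrix;
2. $U_X:=U\cap\operatorname{trop}^{-1}(\beta X)$ is definable for every definable $X\subseteq B$, and $U_{\{0\}}$ is open in $H(K)$;
3. $\Lambda$ is central in $U$, and $\beta^{-1}\circ\operatorname{trop}$ maps it isomorphically onto a lattice in $B$.

Every such $U/\Lambda$ is a definable group. Indeed, let $X$ be a definable fundamental domain for the lattice. Then $U_X$ is a set of representatives, finite-to-one over $H(K)$, and multiplying representatives involves only finitely many elements of $\Lambda$.

For example, $H=\mathbb G_m$, $t=v$, $U=v^{-1}(\Gamma(v(q)))$ and $\Lambda=q^{\mathbb Z}$ give Acosta's group $O(q)/\langle q\rangle$.

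**Theorem A.** *Let $G$ be a group definable in an $\aleph_1$-saturated $p$-adically closed field $K$. There are a definable subgroup $G_1$ of finite index, a finite central subgroup $F\le G_1$, and a connected algebraic group $H$ over $K$ with $\dim H=\dim G$, such that $G_1/F$ is definably isomorphic to a group uniformized by $H$.*

*If $G$ is definably amenable, one can take $F=1$.*

**Corollary B.** *Let $G$ be definable in any $p$-adically closed field $K$. There are definable subgroups $N\trianglelefteq G_1\le G$, with $[G:G_1]$ finite, such that:*

- *$G_1/N$ is definably isomorphic to an abelian group on a bounded subset of some $\Gamma^n$;*
- *$N$ has a definable homomorphism with finite kernel onto an open subgroup of $H(K)$, for some algebraic group $H$ over $K$.*

*If $G$ is definably amenable, this homomorphism can be taken injective.*

**Corollary C** (Conjecture 1.3 of [PYZ]). *Every group definable in $\mathbb Q_p$ has a definable finite-index subgroup which, modulo a finite normal subgroup, is definably isomorphic to an open subgroup of a $p$-adic algebraic group. For definably amenable groups the finite subgroup can be taken trivial.*

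**Corollary D.** *Acosta's theorem holds without the finite kernel: every one-dimensional group definable in a monster model of $\mathrm{Th}(\mathbb Q_p)$ has a definable finite-index subgroup definably isomorphic to a group in one of his eight families.*

The metaplectic group shows that $F$ cannot be removed in general (§9).

The proof first constructs a definable map $G\to H(K)$ that is a homomorphism up to finitely many central errors (§3). Bounded cohomology turns these errors into a real character of a cover of $G$ (§4). We then show that this character is controlled by the value group (§§5–6).

Several ideas have precedents. Quasi-homomorphisms are used to study definable groups in [Hr]. Section 5 is a $p$-adic counterpart of a theorem of Hrushovski and Rideau-Kikuchi [HR] on algebraically closed valued fields. Section 6 uses Skolem's $p$-adic interpolation of powers and, as in [A1], the analytic language.

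## 2. Preliminaries

The objects in Theorem A are described by countably many formulas. By saturation their required properties amount to first-order sentences; for instance, a locally definable map onto a definable set is already onto on a definable piece. Definable amenability does not depend on the model. By embedding countable elementary submodels, it therefore suffices to prove Theorem A in one $\aleph_1$-saturated model.

**In §§2–8, $K$ is an ultrapower of $\mathbb Q_p$ by a nonprincipal ultrafilter on $\mathbb N$.** All integers mentioned are standard. The field $K$ has finitely many extensions of each degree, and each is an ultrapower of a finite extension of $\mathbb Q_p$.

We use quantifier elimination, definable Skolem functions and dimension theory freely, together with the following facts.

**(F1)** Definable groups are definable $C^k$-manifolds, for any $k$. Definable subgroups are closed, and are open if they have full dimension. Definable homomorphisms are continuous and open onto their images. The kernel of the adjoint representation $\mathrm{Ad}$ is abelian-by-finite. See [JY2, §2] and [PY].

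**(F2)** Finitely many translates of a definable subset of $G$ with lower-dimensional complement cover $G$. Definable maps are $C^1$ off a lower-dimensional set. A definable $C^1$ map with zero derivative has finite image; otherwise, differentiate a definable right inverse of one coordinate.

**(F3)** The structure induced on $\Gamma$ is Presburger arithmetic with parameters from $\Gamma$, and it has definable choice [Cl]. Call a set *$\Gamma$-internal* if it is in definable bijection with a subset of some $\Gamma^n$. Such sets are closed under finite unions, finite products and definable images. Every $\Gamma$-internal group has a definable finite-index subgroup definably isomorphic to a box group modulo a lattice ([A2], extending [OV]).

**(F4)** Call a set *an-definable* if it is definable in the expansion of $K$ by restricted power series over $\mathbb Z_p$. Every an-definable subset of $K^1$ is definable [DHM].

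**Lemma 2.1.** *Call $b+p^j\mathcal O^n$, with $b\in\mathbb Z^n$ and $j\in\mathbb N$, a standard ball.*

*(a) Every definable map $\mathcal O^n\to\Gamma^m$ is constant on some standard ball.*

*(b) Every an-definable subset of $\mathcal O$ contains, or is disjoint from, some standard ball.*

*In a definable (respectively an-definable) family, $j$ can be chosen independently of the parameters.*

*Proof.* Each coordinate of the map is $v\circ g$ for a definable function $g$, and $g$ satisfies a nonzero polynomial equation over $K[x]$. By quantifier elimination there are therefore $e\geq1$ and finitely many nonzero polynomials $P_i$ with the following property. Off their zeros, the value of the map at $x$ is determined by the valuations of the $P_i(x)$ and their classes modulo $e$-th powers.

Scale each $P_i$ so that its coefficients have minimal valuation $0$. Its standard part is then a nonzero polynomial over $\mathbb Z_p$. Choose $b\in\mathbb Z^n$ where none of these standard parts vanishes. Each $v(P_i(b))$ is a standard integer, so on a small standard ball around $b$ every $P_i(x)/P_i(b)$ is a unit and an $e$-th power. This proves (a).

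Part (b) follows from (a) and (F4). Uniformity follows from saturation. ∎

The *defect* of a map $\sigma$ between abelian groups is $\sigma(x)+\sigma(y)-\sigma(x+y)$.

**Lemma 2.2.** *Suppose $0\in\Omega$ and the defect of $\sigma$ is constant on $(x_0+\Omega)\times(y_0+\Omega)$. Then $s(u)=\sigma(x_0+u)-\sigma(x_0)$ satisfies $s(u+w)=s(u)+s(w)$ whenever $u,w,u+w\in\Omega$.*

*Proof.* We have $\sigma(x_0+u+w)+\sigma(y_0)=\sigma(x_0+u)+\sigma(y_0+w)$. Subtract the same equation with $u=0$. ∎

Let $L=\prod L_i$ be an adjoint semisimple group over $\mathbb Q_p$, with $\mathbb Q_p$-simple factors $L_i$. Let $L_i^+\le L_i(\mathbb Q_p)$ be the image of the $\mathbb Q_p$-points of the simply connected cover. It is a definable normal subgroup of finite index. Write $L_I^+=\prod_{i\in I}L_i^+$.

**Lemma 2.3.** *Let $D\le L(\mathbb Q_p)$ be open, and let $I$ be the set of $i$ for which the projection of $D$ to $L_i(\mathbb Q_p)$ is not compact. Then $L_I^+\subseteq D$, and $L_I^+$ is perfect of finite commutator width.*

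*Proof.* For $i\in I$ the group $L_i$ is isotropic. By theorems of Platonov and Tits [PR, §7.2], $L_i^+$ is simple and is contained in every nontrivial subgroup of $L_i(\mathbb Q_p)$ that it normalizes. It is also contained in every noncompact open subgroup [Pr]. So $L_i^+$ lies in the projection of $D$, hence normalizes the open group $D\cap L_i(\mathbb Q_p)$, and hence lies in $D$.

By the Baire category theorem, commutator length is bounded on compact subsets of $L_i^+$. In the simply connected cover choose, for each simple relative reflection $w$, a nonzero cocharacter $\lambda_w$ of a maximal split torus that $w$ inverts. The products $\prod_w\lambda_w(x_w^2)$ form a finite-index subgroup of that torus, and $\lambda_w(x^2)=[\lambda_w(x),w]$. The Cartan decomposition now bounds commutator length on all of $L_i^+$. ∎

## 3. A quasi-homomorphism to an algebraic group

For a connected algebraic group $H$, write $Z(H)$ for its centre and $H_{\rm aff}$ for its largest connected linear subgroup. Then $H/H_{\rm aff}$ is an abelian variety, $\ker\mathrm{Ad}=Z(H)$, and $H=Z(H)H_{\rm aff}$. Put $d=\dim G$.

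**Proposition 3.1.** *After replacing $G$ by a definable finite-index subgroup, there are a connected algebraic group $H$ of dimension $d$, a central subgroup $\Delta\cong\mathbb Z^k$ of $H(K)$, and a definable map $f:G\to H(K)$ with finite fibres, such that*
$$c(x,y)=f(x)f(y)f(xy)^{-1}$$
*takes finitely many values, all in $\Delta$.*

*Proof.* **Step 1: a local isomorphism.** By [HP, Proposition 3.1], over suitable parameters there are a connected algebraic group $H$, independent generic points $a,b\in G$, and independent generic points $a',b'\in H(K)$, such that $a,b,ab$ are interalgebraic with $a',b',a'b'$ respectively.

Since $\mathrm{acl}=\mathrm{dcl}$ in the field sort, we get definable local diffeomorphisms with $f_1(x)f_2(y)=f_3(xy)$ near $(a,b)$. Thus $f_1(au)f_2(wb)=f_1(auw)f_2(b)$ for $u,w$ near $1$. It follows that $\varphi(u)=f_1(a)^{-1}f_1(au)$ is a local group isomorphism.

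Identify the tangent spaces at $1$ by $d\varphi$. Let $\omega_G,\omega_H$ be the left Maurer–Cartan forms. Call a definable $C^1$ map $f$ from an open subset of $G$ to $H(K)$ **flat** if
$$\mathrm{Ad}\,f(x)=\mathrm{Ad}\,x\qquad\text{and}\qquad f^*\omega_H=\omega_G .$$
The map $\varphi$ is flat near $1$. If $f$ is flat and $\mathrm{Ad}\,h=\mathrm{Ad}\,g$, then the translate $x\mapsto hf(g^{-1}x)$ is flat.

**Step 2: adjoint images.** Let $V$ be a small open definable neighbourhood of $1$ in $G$. The nonempty fibres of $\mathrm{Ad}|_V$ are open in cosets of $\ker \mathrm{Ad}$, so $\dim\mathrm{Ad}(V)=\dim\mathrm{Ad}(G)$. Also $\mathrm{Ad}(V)=\mathrm{Ad}(\varphi V)$ is Zariski dense in $\mathrm{Ad}(H)$. Hence $\mathrm{Ad}(H)$ is the identity component of the Zariski closure of $\mathrm{Ad}(G)$.

The map $H_{\rm aff}\to\mathrm{Ad}(H)$ is surjective. Linear algebraic groups over $K$ have finite first Galois cohomology [Se, III §4], so $\mathrm{Ad}(H(K))$ has finite index in $\mathrm{Ad}(H)(K)$. After passing to finite index we may thus assume
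$$\mathrm{Ad}(G)\subseteq\mathrm{Ad}(H(K)).$$
Flat maps now exist near every point of $G$.

**Step 3: a flat map on a large set.** Choose a definable $\sigma:G\to H(K)$ with $\mathrm{Ad}\,\sigma(x)=\mathrm{Ad}\,x$. Off a closed set of lower dimension, $\sigma$ is $C^1$; there put $\theta=\sigma^*\omega_H-\omega_G$. Let $Z=Z(H)^0$. Locally $\sigma$ is a flat map times a central map. So locally $\theta=z^*\omega_H$ for a definable $C^1$ map $z$ into $Z(K)$.

Discarding a set of lower dimension, partition $G$ into finitely many open sets $X$ as follows. Each $X$ lies in a chart, and the graph over $X$ of the coefficients of $\theta$ lies in an irreducible $d$-dimensional $K$-variety $V_X$. Thus $\theta|_X$ is the restriction of a regular form on $V_X$.

Take a local solution $z$ on a nonempty open subset of $X$. After shrinking that subset, the graph of $z$ is a Zariski-dense set of smooth points of an irreducible $d$-dimensional $K$-variety $V'\subseteq V_X\times Z$. Then $V'\to V_X$ is dominant of some finite degree $n$, and $z^*\omega_H=\theta$ holds as an identity of rational forms on $V'$.

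View $z$ as a point of $Z(K(V'))$. The product of its conjugates under the $n$ embeddings over $K(V_X)$ is a rational map $w_X:V_X\dashrightarrow Z$ with $w_X^*\omega_H=n\theta$. Taking powers, we may use the same $n$ for all $X$.

Let $q:H\to H/Z[n]$ be the quotient by the $n$-torsion of $Z$, and identify Lie algebras by $dq$. There is a homomorphism $\iota:Z\to H/Z[n]$ with central image such that $\iota(z^n)=q(z)$. Its derivative is multiplication by $1/n$. Therefore $(q\circ\sigma)\cdot(\iota\circ w_X)^{-1}$ is flat wherever it is defined.

Replace $H$ by $H/Z[n]$. We now have a flat map on an open set with lower-dimensional complement.

**Step 4: finitely many errors.** By (F2) and translation, $G$ is covered by the domains of finitely many flat maps $f_i$. They have invertible derivatives, hence finite fibres.

The maps $(x,y)\mapsto f_i(x)f_j(y)$ and $(x,y)\mapsto f_l(xy)$ both pull $\omega_H$ back to $\mathrm{Ad}(y)^{-1}\omega_G(x)+\omega_G(y)$. So $f_i(x)f_j(y)f_l(xy)^{-1}$ has zero derivative, and therefore finite image. Its values have trivial adjoint action, so they are central.

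Define $f(x)=f_i(x)$ for the least possible $i$, and let $\Delta$ be the group generated by the values of $c$. Finally divide $H$ by the finite torsion subgroup of $\Delta$. ∎

## 4. A real character

Fix the data of Proposition 3.1 and put
$$\widetilde G=\{(g,\delta f(g)):g\in G,\ \delta\in\Delta\}\le G\times H(K).$$
This is a central extension of $G$ by $\Delta=\mathbb Z^k$. Let $\rho:\widetilde G\to H(K)$ be the second projection, and put $\kappa(g,\delta f(g))=\delta$.

The function $\kappa$ is bounded on each definable subset of $\widetilde G$, so $\rho$ is finite-to-one on each such subset. With $C_0=\max|c|$ we have $|\kappa(xy)-\kappa(x)-\kappa(y)|\le C_0$. Hence the limit
$$\chi(x)=\lim_{n\to\infty}\kappa(x^n)/n\in\mathbb R^k$$
exists and satisfies $|\chi(x)-\kappa(x^n)/n|\le C_0/n$. It restricts to the identity on $\Delta$. For each $\varepsilon>0$ the estimate provides a definable set $X_\varepsilon$ with
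$$\{|\chi|\le\varepsilon\}\subseteq X_\varepsilon\subseteq\{|\chi|<2\varepsilon\}.$$

**Proposition 4.1.** *The map $\chi$ is a homomorphism.*

*Proof.* We use continuous bounded cohomology $H^2_{cb}$ with real coefficients, through the following facts.

- It can be computed with bounded Borel cochains [BIW, §2.3].
- It is unchanged on dividing by a closed amenable normal subgroup, and restriction to an open finite-index subgroup is injective [Mo1, §§8.5–8.6].
- It vanishes for the group of $\mathbb Q_p$-points of any algebraic group over $\mathbb Q_p$ [Mo2, Theorem A].

First, $H^2_{cb}(E)=0$ for every group $E$ definable in $\mathbb Q_p$. To see this, pass to finite index so that the Zariski closure of $\mathrm{Ad}(E)$ is connected, and let $L$ be its largest adjoint semisimple quotient. By (F1), the map $E\to L(\mathbb Q_p)$ has amenable kernel and open image $D$. By Lemma 2.3, $D$ has an open finite-index subgroup that is the product of $L_I^+$ and a compact group. Since $L_I^+$ is the quotient of a $p$-adic algebraic group by a finite subgroup, the claim follows.

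Now let $c'$ be a definable $2$-cocycle on such an $E$, with values in the finite set $c(G\times G)$. By the claim, $c'$ is the coboundary of a bounded $\mathbb R^k$-valued function. So on the corresponding extension of $E$, the coordinate $\kappa$ is at bounded distance from a homomorphism. That homomorphism must be $\lim\kappa(x^n)/n$, so the distance is at most $C_0$. Therefore
$$|\kappa((xy)^n)-\kappa(x^n)-\kappa(y^n)|\le3C_0 .$$

The left side is expressed through the cocycle and depends only on the images of $x,y$ in $E$. For each $n$ the inequality is thus a first-order statement, valid for all parameters in $\mathbb Q_p$ that define a group and such a cocycle. It therefore holds in $\widetilde G$. Divide by $n$ and let $n\to\infty$. ∎

## 5. Tropicalizing an algebraic group

**Proposition 5.1.** *Let $H$ be a connected algebraic group over $K$. There exist*

- *a definable homomorphism $t:H(K)\to B_H/\Lambda_H$ to a box group modulo a lattice,*
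- *an algebraic homomorphism $\psi:H\to J$ to an abelian variety, with linear kernel,*
- *a finite extension $K'/K$ and a definable subgroup $J_b\le J(K')$,*

*such that:*

*(a) $\psi(\ker t)\subseteq J_b$;*

*(b) $J_b$ is an-definably isomorphic to some $(\mathcal O^n,+)$, by an ultraproduct of topological isomorphisms;*

*(c) $v(\xi(h))=0$ for every $h\in\ker t\cap H_{\rm aff}(K)$ and every character $\xi$ of $H_{\rm aff}$ over $K^{\rm alg}$.*

*Proof.* **Step 1: reduction to a Jacobian.** Dividing $H$ by the common kernel of the characters of $H_{\rm aff}$ gives a semi-abelian variety $S_0$. It is an extension of $A=H/H_{\rm aff}$ by the largest torus quotient $T$ of $H_{\rm aff}$.

Choose a smooth projective curve $C$ over $K$, of genus $g\ge2$, whose Jacobian $J$ surjects onto $A$ [Mi, Theorem 10.1]. By Poincaré reducibility there is a homomorphism $A\to J$ whose composite with $J\to A$ is multiplication by some $n_0\ge1$. Together with multiplication by $n_0$ on $S_0$, it gives a homomorphism with finite kernel
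$$S_0\to S:=S_0\times_AJ .$$
Let $\pi:H\to S$ be the composite. The group $S$ is an extension of $J$ by $T$.

Choose a finite extension $K'/K$, with valuation ring $\mathcal O'$, such that:

- $T$ splits over $K'$.
- There is $x_0\in C(K')$ such that every point of $J(K)$ is $\sum_{i=1}^g[x_i-x_0]$ with $x_i\in C(K')$. This is possible by Riemann–Roch, since $K$ has finitely many extensions of each degree.
- $C$ has a stable model $\mathcal C$ over $\mathcal O'$. This is possible by properness of $\overline{\mathcal M}_g$ [DM].
- Every node of the special fibre is rational and has an étale neighbourhood, with trivial residue extension, that is étale over $\operatorname{Spec}\mathcal O'[u,w]/(uw-\varpi)$ for some $\varpi\in\mathcal O'$.

Then $\mathcal J=\mathrm{Pic}^0_{\mathcal C/\mathcal O'}$ is a semi-abelian scheme with generic fibre $J$ [BLR, §9.4].

Write $K'$ as the ultrapower of a finite extension $E/\mathbb Q_p$. The schemes and charts just chosen descend to a finitely generated $\mathcal O_E$-subalgebra $R\subseteq\mathcal O'$. They are therefore ultraproducts of data of the same kind over $\mathcal O_E$. We identify the value group of $K'$ with $\Gamma$ by rescaling.

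**Step 2: congruence subgroups.** For $j\ge2$ let $J_j$ be the kernel of $\mathcal J(\mathcal O')\to\mathcal J(\mathcal O'/p^j)$. It is definable and has finite index in $\mathcal J(\mathcal O')$. Étale coordinates $z$ along the zero section identify $J_2$ definably with $(p^2\mathcal O')^g$, and identify cosets of $J_j$ with cosets of $(p^j\mathcal O')^g$.

Enlarging $R$, assume that the formal group law in these coordinates is defined over $R$. So are its invariant forms and vector fields. Hence all iterated derivatives at $0$ of the formal logarithm and exponential lie in $R$.

It follows that $p^{-2}\log(p^2z)$ and $p^{-2}\exp(p^2z)$ are restricted power series over $\mathcal O_E$ in $z$ and the generators of $R$. So each $J_j$ satisfies (b).

**Step 3: the image of $J(K)$ in $J(K')/\mathcal J(\mathcal O')$ is $\Gamma$-internal.** For $x\in C(K')$ let $\operatorname{pos}(x)$ consist of the reduction of $x$ and, if that reduction is a node, the value $v(u(x))$ in the chosen chart. By Hensel's lemma $x$ lifts uniquely to the pointed étale neighbourhood. So $\operatorname{pos}$ is a definable map to a $\Gamma$-internal set.

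We claim that $\operatorname{pos}(x)=\operatorname{pos}(y)$ implies $[x-y]\in\mathcal J(\mathcal O')$. By Łoś's theorem it suffices to check this over $\mathcal O_E$.

There the minimal desingularization replaces each node by a chain of lines, and $v(u(x))$ specifies the line to which $x$ reduces. Thus $x$ and $y$ reduce to smooth points of the same irreducible component of the regular model. The map $x'\mapsto[x'-y]$ extends to a map from the smooth locus of this model to the Néron model. It sends the connected smooth part of that component into the identity component. The identity component of the Néron model is $\mathcal J$ [BLR, §7.4], which proves the claim.

The class of $\sum_i[x_i-x_0]$ therefore depends only on $(\operatorname{pos}(x_i))_i$, and Step 3 follows.

**Step 4: the torus.** Write $T(K')=(K'^\times)^m$ and put $\overline S=S(K')/(\mathcal O'^\times)^m$. By Hilbert's Theorem 90 we have an exact sequence
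$$0\to\Gamma^m\to\overline S\to J(K')\to0 .$$
Skolem functions give a definable set-theoretic section $\sigma$. By Lemma 2.1, its defect is constant on a product of two cosets of some $J_j$. Put $J_b=J_j$. Lemma 2.2 gives a definable homomorphic section $s:J_b\to\overline S$.

The group $Y=\overline S/s(J_b)$ is an extension of $J(K')/J_b$ by $\Gamma^m$. We claim that this extension has a definable set-theoretic section.

For each coset $\eta$ of $J_b$, the map $\sigma$ sends $\eta$ into the fibre $Y_\eta$, which is a $\Gamma^m$-torsor. By Lemma 2.1 there is $l$, independent of $\eta$, such that this map is constant on some coset of $J_l$ in $\eta$. The constant values obtained in this way form a finite nonempty subset of $Y_\eta$. Taking its lexicographically least element defines the section.

Consequently the preimage in $Y$ of a $\Gamma$-internal subset of $J(K')/J_b$ is $\Gamma$-internal.

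Let $n=[\mathcal J(\mathcal O'):J_b]$. By Step 3, the image of $nJ(K)$ in $J(K')/J_b$ is $\Gamma$-internal. So the image of $H(K)$ in $Y$ under $n\pi$ is a $\Gamma$-internal abelian group. By (F3), after replacing $n$ by a multiple, this image lies in a subgroup of the form $B_H/\Lambda_H$.

Let $t$ and $\psi$ be the maps induced by $n\pi$. The kernel of $\psi$ has identity component $H_{\rm aff}$, and (a) holds by construction. If $h\in\ker t\cap H_{\rm aff}(K)$, then a positive power of its image in $T$ lies in $(\mathcal O'^\times)^m$. This gives (c). ∎

## 6. The character is controlled by the value group

Say that a definable subset $P$ of a definable group $Q$ has **analytic powers** if there are $e\ge1$ and an an-definable map $P\times\mathcal O\to Q$, $(h,\tau)\mapsto h^{[\tau]}$, such that $h^{[n]}=h^{en}$ for all $n\in\mathbb N$.

**Lemma 6.1.** *The group $J_b$ has analytic powers. So does the set of matrices in $\mathrm{GL}_m(K)$ all of whose eigenvalues have valuation $0$.*

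*Proof.* The first assertion follows from Proposition 5.1(b).

For the second, the characteristic polynomial $P_h$ lies in $\mathcal O[X]$ and has unit constant term. So $X$ is a unit in $(\mathcal O/p^2)[X]/(P_h)$, a ring with $p^{2m}$ elements. For $e=(p^{2m})!$ we get $X^e\equiv1+p^2R_h(X)\pmod{P_h}$, where $R_h\in\mathcal O[X]$ has degree less than $m$ and depends definably on $h$.

Reduce the series
$$\sum_{i\ge0}\binom{\tau}{i}p^{2i}R_h(X)^i$$
modulo $P_h$. Since $v(p^{2i}/i!)\ge i$, its $m$ coefficients are restricted power series over $\mathbb Z_p$ in $\tau$ and the coefficients of $P_h$ and $R_h$. Evaluating at $X=h$ defines $h^{[\tau]}$. ∎

**Lemma 6.2.** *Let $M\le\widetilde G$ meet each definable set in a definable set. Let $\phi:M\to Q$ be a locally definable homomorphism with $\chi(\ker\phi)$ discrete, and let $P\subseteq Q$ have analytic powers. Then there is $\delta>0$ such that*
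$$x\in M,\quad\phi(x)\in P,\quad|\chi(x)|<\delta\quad\Longrightarrow\quad\chi(x)=0 .$$

*Proof.* Choose $\varepsilon>0$ so that all nonzero elements of $\chi(\ker\phi)$ have norm greater than $5\varepsilon$. For $h\in P$ put
$$W_h=\{\tau\in\mathcal O:h^{[\tau]}\in\phi(M\cap X_\varepsilon)\}.$$
By Lemma 2.1 there is $j$ such that each $W_h$ contains, or is disjoint from, a ball $b+p^j\mathcal O$ with $0\le b<p^j$. Put $\delta=\varepsilon/(ep^j)$.

Let $x$ be as in the statement, and take the $b$ corresponding to $h=\phi(x)$. Since $x^{eb}\in X_\varepsilon$, we have $b\in W_h$. So $W_h$ contains the whole ball. Hence all the points
$$e(b+p^jn)\chi(x),\qquad n\in\mathbb N,$$
lie within $2\varepsilon$ of $\chi(\ker\phi)$. The first has norm less than $\varepsilon$, and consecutive ones differ by less than $\varepsilon$. By the choice of $\varepsilon$, they all lie within $2\varepsilon$ of $0$. Thus $\chi(x)=0$. ∎

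Let $L$ be the largest adjoint semisimple quotient of $H$. There are finitely many semisimple Lie algebras of each dimension over $\mathbb Q_p$ [Se, III §4]. By Łoś's theorem we may therefore regard $L$ as defined over $\mathbb Q_p$.

The map $\rho$ induces a definable homomorphism $G\to L(K)$. Its image $D$ has full dimension, so it is open. By Lemma 2.3 and Łoś's theorem, there is a set $I$ such that:

- $D$ contains the ultrapower $L_I^+(K)$ of $L_I^+$, which is a perfect group;
- the projection of $D$ to $\prod_{i\notin I}L_i(K)$ is an ultraproduct of compact groups.

Apply Proposition 5.1 to $H$, and put
$$M=\ker(t\rho),\qquad N_0=M\cap\ker\chi .$$
Since $N_0\cap\Delta=1$, we also regard $N_0$ as a normal subgroup of $G$.

**Proposition 6.3.** *The group $N_0$ is definable and open in $G$, and $G/N_0$ is abelian and $\Gamma$-internal. The map $t\rho$ is finite-to-one on definable subsets of $\widetilde G/N_0$.*

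*Proof.* We first show that $\chi(M')$ is discrete, where $M'=M\cap\ker(\psi\rho)$.

Embed $\ker\psi$ in some $\mathrm{GL}_m$. The group $\chi(\ker\rho)$ is discrete, because $\rho$ is finite-to-one on each $X_\varepsilon$. By Lemmas 6.1 and 6.2, it suffices to find $e\ge1$ with the following property: for each $x\in M'$ there is $x'\in M'$ such that $\chi(x')=e\chi(x)$ and all eigenvalues of $\rho(x')$ are units.

Let $e$ be divisible by the number of components of $\ker\psi$ and by every index $[L_i(\mathbb Q_p):L_i^+]$. The $I$-component of the image of $x^e$ in $L(K)$ lies in the perfect subgroup $L_I^+(K)$ of $D$. So there is $y\in[\widetilde G,\widetilde G]$ such that $x'=x^ey$ has trivial $I$-component. We have $x'\in M'$, $\chi(x')=e\chi(x)$ and $\rho(x')\in H_{\rm aff}(K)$.

By the compactness of the remaining projections, $\rho(x')$ has unit eigenvalues on $\operatorname{Lie}L$. By Proposition 5.1(c), all characters of $H_{\rm aff}$ take unit values on it.

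Over $K^{\rm alg}$, the semisimple part of $\rho(x')$ lies in a maximal torus of $H_{\rm aff}$. The character group of that torus is rationally spanned by the characters of $H_{\rm aff}$ and the roots of $L$. So all eigenvalues of $\rho(x')$ are units, and $\chi(M')$ is discrete.

Now apply Lemma 6.2 to $\psi\rho:M\to J_b$, whose kernel is $M'$. It shows that **$\chi(M)$ is discrete**.

For small $\varepsilon$ we therefore have $N_0=M\cap X_\varepsilon$, which is definable. The quotient $\widetilde G/N_0$ is abelian, since $\chi$ and $t\rho$ have abelian targets. As $M/N_0\cong\chi(M)$ and $\chi$ is bounded on definable sets, $t\rho$ is finite-to-one on definable subsets of $\widetilde G/N_0$.

For small $\varepsilon$, the map $t\rho$ is even injective on $X_\varepsilon N_0/N_0$, so this set is $\Gamma$-internal. Since $\chi$ is bounded on $\{\kappa=0\}$, finitely many translates of $X_\varepsilon$ cover that set. Hence $G/N_0$ is $\Gamma$-internal.

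Finally, by Lemma 2.1 the map $G\to G/N_0$ is constant on a ball in a chart. So $N_0$ is open. ∎

## 7. Removing the finite kernel

The group $F_0=N_0\cap\ker\rho$ is finite and normal in $G$.

**Proposition 7.1.** *If $G$ is definably amenable, then $N_0$ has a definable characteristic subgroup $N$ of finite index with $N\cap F_0=1$.*

*Proof.* First, $I=\varnothing$. Otherwise take $i\in I$ and a minimal parabolic subgroup $P$ of $L_i$ over $\mathbb Q_p$. Push an invariant Keisler measure on $G$ forward to $(L_i/P)(K)$ by an orbit map. Restricting to clopen sets defined over $\mathbb Q_p$ gives an $L_i^+$-invariant probability measure on the compact space $(L_i/P)(\mathbb Q_p)$. This is impossible, since $P(\mathbb Q_p)$ is amenable and $L_i^+$ is not.

Write $N_0$ as an ultraproduct of groups $N_\nu$ definable in $\mathbb Q_p$. The following statements hold for almost all $\nu$, and "bounded" means bounded independently of $\nu$.

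The kernel of $H_{\rm aff}\to T\times L$ has unipotent identity component. By Proposition 5.1 and $I=\varnothing$, each $N_\nu$ therefore has a finite series of closed normal subgroups whose factors are compact or are closed subgroups of $p$-adic unipotent groups. Such groups are locally elliptic, and local ellipticity is preserved by extensions. Hence $N_\nu$ is an increasing union of compact open subgroups [CH, §4.D].

Let $V$ be one of these subgroups. Using $\rho$ and $\psi$, we see that $V$ has a normal series with three factors:

- a finite group of bounded order;
- a compact subgroup of $\mathrm{GL}_m(\mathbb Q_p)$, which is conjugate into $\mathrm{GL}_m(\mathbb Z_p)$;
- a closed subgroup of $\mathbb Z_p^n$.

Here $m$ and $n$ are fixed. So $V$ has bounded rank and has a normal pro-$p$ subgroup of bounded index. Moreover the orders of its torsion elements divide a fixed integer $e$.

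By [DDMS, Theorem 3.10], $V$ has a powerful normal pro-$p$ subgroup $V'$ whose index divides a fixed integer $l$. For any $i\ge1$, the $i$-th powers in $V'$ form a subgroup, of index bounded in terms of $i$ and the rank [DDMS, Theorem 3.6]. The subgroup of $e$-th powers is torsion-free: if $x^e$ is torsion then so is $x$, and so $x^e=1$.

Let $\Sigma(V)$ be the set of $le$-th powers in $V$. It lies in this torsion-free subgroup. It also contains the $le$-th powers of $V'$, which form a normal subgroup of $V$ of index at most some fixed $b$. Hence the set $\Sigma(V)^b$ of $b$-fold products is a torsion-free subgroup of $V$ of index at most $b$.

This conclusion passes to the increasing union $N_\nu$. By Łoś's theorem, $N=\Sigma(N_0)^b$ is as required. ∎

**Corollary 7.2.** *There are a definable finite-index subgroup $G_1\le G$, with preimage $\widetilde G_1$ in $\widetilde G$, and a definable finite-index subgroup $N\le N_0$ with $N\trianglelefteq\widetilde G_1$, such that:*

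- *$G_1/N$ is a box group modulo a lattice;*
- *$F=N\cap\ker\rho$ is central in $G_1$, and is trivial if $G$ is definably amenable.*

*Proof.* By (F3), for the first condition it suffices to make $G_1/N$ $\Gamma$-internal. In general, let $G_1$ be the centralizer of $F_0$ and put $N=N_0\cap G_1$.

In the amenable case take $N$ from Proposition 7.1. The centralizer of the finite group $N_0/N$ in $G/N$ has finite index. It is a central extension of a $\Gamma$-internal abelian group $P$ by a finite group, of order $b$ say. On it the map $x\mapsto x^{2b}$ is a homomorphism that factors through $P$. Its image is therefore $\Gamma$-internal. The image has finite index because $P/2bP$ is finite by (F3). Let $G_1/N$ be this image. ∎

## 8. Proof of Theorem A

**Lemma 8.1.** *Let $B$ be a box group.*

*(a) Let $\widetilde P$ be an abelian extension of a definable group $P$ by $\mathbb Z^k$, given by a definable cocycle with finite image. Let $\alpha:B\to P$ be a locally definable homomorphism. Then for some $n\ge1$, the restriction $\alpha|_{nB}$ lifts to a locally definable homomorphism $nB\to\widetilde P$.*

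*(b) Every locally definable homomorphism $B\to\Gamma^m$ is given by an integer matrix. If it is finite-to-one on definable sets, it is injective.*

*Proof.* (a) It suffices to treat each factor of $B$. Let $\sigma:B\to\widetilde P$ be $\alpha$ followed by the given section. On definable sets its defect is a Presburger-definable function with finite image.

Suppose $B=\Gamma$. By quantifier elimination there is $n$ such that, for every $x$, the element $\sigma(x+y)-\sigma(y)$ is constant for all large $y\in n\Gamma$. This eventual value is a definable function of $x$. It lifts $\alpha$ and is additive on $n\Gamma$.

Suppose $B=\Gamma(a)$. On $[0,a]^2$ the defect is determined by finitely many congruences and linear inequalities. Choose $(x_0,y_0)$ so that the standard part of $(x_0/a,y_0/a)$ lies in $(0,1)^2$ and avoids the corresponding real lines. For suitable $n$, the defect is then constant on $(x_0+\Omega)\times(y_0+\Omega)$, where
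$$\Omega=\{u\in n\Gamma:n|u|\le a\}.$$
Lemma 2.2 gives a lift $s$ of $\alpha$ that is additive on $\Omega$. With $a'=\max\Omega$, the formula
$$s(ja'+u)=js(a')+s(u)\qquad(j\in\mathbb Z,\ u\in\Omega,\ 0\le u<a')$$
extends it to a locally definable homomorphism on $n\Gamma(a)$.

(b) On a factor $\Gamma(a)$ the map is affine on some set $x_0+\Omega$ as above. On a factor $\Gamma$ it is affine on a ray in some $n\Gamma$. In either case, differences of points of this set generate $n$ times the factor.

Since the target is torsion-free, the map on each factor is multiplication by a rational vector. Evaluating at $1$ shows that this vector is integral. If the resulting matrix is not injective, it kills a nonzero integer vector $w$. The infinite set $\mathbb Zw$ lies in a definable subset of $B$, so the map is then not finite-to-one on definable sets. ∎

*Proof of Theorem A.* Take $G_1,N,F$ from Corollary 7.2, and let $\alpha:B\to G_1/N$ be the quotient map from a box group.

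The commutator subgroup of $\widetilde G_1$ lies in $\Delta N\cap\ker\chi=N$. So $\widetilde G_1/N$ is an abelian extension of $G_1/N$ by $\Delta$. It has a definable section: in each fibre, take the lexicographically least point in the image of $\{\kappa=0\}$. Thus Lemma 8.1(a) applies to this extension. It also applies to $B_H\to B_H/\Lambda_H$.

Apply it twice, and identify $nB$ with $B$ by rescaling. We obtain $n\ge1$ and locally definable homomorphisms
$$\ell:B\to\widetilde G_1/N\quad\text{lifting }n\alpha,\qquad\qquad\beta:B\to B_H\quad\text{lifting }t\rho\ell .$$

The kernel $\Lambda'$ of $n\alpha$ is a lattice in $B$, and the image of $n\alpha$ is definable of finite index. Shrink $G_1$ so that this image is $G_1/N$.

The map $\ell$ is finite-to-one on definable sets, because $n\alpha$ is. By Proposition 6.3 the same holds for $t\rho\ell$, and hence for $\beta$. By Lemma 8.1(b), $\beta$ is injective and is given by an integer matrix.

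Now put
$$W=\{(x,b)\in\widetilde G_1\times B:xN=\ell(b)\}.$$
This is an extension of $B$ by $N$, and the preimage in $W$ of each definable subset of $B$ is definable. Consider two homomorphisms on $W$.

- The projection $W\to G_1$ is surjective. Its kernel $\Lambda_W$ consists of the pairs with $x\in\Delta$. So $\Lambda_W$ is central and maps isomorphically onto $\Lambda'$.
- The map $(x,b)\mapsto(\rho(x),\beta(b))$ takes $W$ into the tropical cover $\widetilde H$ associated with $t$. Its kernel is $F$, because $\beta$ is injective.

Let $U$ and $\Lambda$ be the images of $W$ and $\Lambda_W$ in $\widetilde H$. The group $U_{\{0\}}=\rho(N)$ has dimension $d$, so it is open in $H(K)$. The remaining parts of conditions (1)–(3) in §1 hold by construction. Finally,
$$G_1/F\;\cong\;W/F\Lambda_W\;\cong\;U/\Lambda ,$$
and the composite isomorphism is definable. ∎

## 9. The corollaries, and sharpness

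In a uniformized group $U/\Lambda$, consider the subgroup
$$U^\circ=\ker(\mathrm{st}\circ\beta^{-1}\circ\operatorname{trop})\le U .$$
It is type-definable, has bounded index, and meets $\Lambda$ trivially. Its intersection with $\Lambda_H$ lies in a definable subset of $B_H$, so it is finite, and hence trivial. Thus $U^\circ$ embeds both in $U/\Lambda$ and in $H(K)$.

*Proof of Corollary B.* For fixed defining formulas, the conclusion is first-order in their parameters. We may therefore assume that $K$ is $\aleph_1$-saturated and apply Theorem A.

The definable normal subgroup $U_{\Gamma^s\times\{0\}}$ of $U$ lies in $U^\circ$, so it embeds in $H(K)$ with open image. Let $N$ be the preimage in $G_1$ of its image in $U/\Lambda$. Then $G_1/N$ is the quotient of $\prod\Gamma(a_i)$ by a lattice, which is bounded. ∎

*Proof of Corollary C.* Apply Corollary B with $K=\mathbb Q_p$. Bounded subsets of $\mathbb Z^n$ are finite, so $N$ has finite index in $G$. ∎

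*Proof of Corollary D.* A one-dimensional definable group $G$ is abelian-by-finite [PY], hence amenable. So Theorem A holds with $F=1$. Then $U^\circ$ gives a type-definable subgroup of bounded index in $G$, with an *injective* type-definable homomorphism to a connected one-dimensional algebraic group.

Acosta proves in [A1, §§4–7] that a one-dimensional group with such a subgroup has a definable finite-index subgroup on his list. The finite kernel in his main theorem arises only because the homomorphism supplied by [MOS] need not be injective. ∎

**The finite kernel is necessary in general.** The metaplectic double cover $\mathrm{Mp}_2$ of $\mathrm{SL}_2$ is definable, since Kubota's cocycle is given by Hilbert symbols [Ku]. The group $\mathrm{Mp}_2(\mathbb Q_p)$ has centre of order $4$. It has no proper finite-index subgroup, because $\mathrm{SL}_2(\mathbb Q_p)$ has none and the cover does not split.

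Suppose Theorem A held for $\mathrm{Mp}_2$ with $F=1$. The proofs above would then embed $\mathrm{Mp}_2(\mathbb Q_p)$ as an open subgroup of $H(\mathbb Q_p)$, with $H$ connected and $\operatorname{Lie}H=\mathfrak{sl}_2$. By Zariski density its centre would lie in $Z(H)$, which has order at most $2$. This is a contradiction.
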